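\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Tor}{Tor}
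\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{An Effective Ordinary Differential Nullstellensatz with Optimal Dependence on the Degree: Exponent, Order and Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be an ordinary differential field of characteristic $0$. Let $f_1,\dots,f_s$ be differential polynomials over $K$ in $n$ unknowns, of order at most $e\ge 1$ and degree at most $d$, and put $N=n(e+1)$. We prove that every $f$ of order at most $e$ that vanishes on their common solutions satisfies an identity $f^M=\sum_{i}\sum_{j\le L}p_{ij}f_i^{(j)}$, where $L=M=(2N)^{2N^2}d^N$ and all terms have degree at most $M(1+\deg f)$. Earlier bounds for the exponent $M$ and for the degrees were exponential in a power of $d$ and triply exponential in $N$. The factor $d^N$ is optimal in each of the three bounds. In contrast with the algebraic case, the exponent admits no bound of the form $d^{O(N)}$. For explicit systems its worst-case growth is $(nd)^{\Theta(n)}$.
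\end{abstract}

\section{Introduction}

Hilbert's Nullstellensatz expresses a power $f^M$ of a polynomial vanishing on the common zeros of $f_1,\dots,f_s$ as a combination of the $f_i$. The size of this expression has been well understood since the work of Brownawell \cite{Br}, Koll\'ar \cite{Ko88} and Jelonek \cite{Je}. For equations of degree $d$ in $N$ variables one can take $M=d^N$, with terms of degree about $d^N(1+\deg f)$.

In the differential Nullstellensatz, which goes back to Ritt \cite{Ri}, the expression is
\begin{equation}\label{eq:cert}
f^M=\sum_{i=1}^s\sum_{j=0}^{L}p_{ij}\,f_i^{(j)}.
\end{equation}
There are now three quantities to estimate: the order $L$, the exponent $M$ and the degrees of the terms. Suppose that there are $n$ unknowns, that $f$ and the $f_i$ have order at most $e$ and degree at most $d$, and put $N=n(e+1)$.

Golubitsky, Kondratieva, Ovchinnikov and Szanto \cite{GKOS} bounded $L$ by means of the Ackermann function. For one derivation and constant coefficients, D'Alfonso, Jeronimo and Solern\'o \cite{DJS} obtained
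\[
L\le (n\epsilon d)^{2^{c(n\epsilon)^3}},\qquad M=d^{\,n(\epsilon+L+1)},\qquad \epsilon=\max\{2,e\}.
\]
Gustavson, Kondratieva and Ovchinnikov \cite{GKO} extended their method to arbitrary coefficients and several derivations. The best published order bound that we know in the ordinary case is $L\le d^{(N-m+1)2^{m+1}}$ for $d\ge2$, due to Ovchinnikov, Pogudin and Vo \cite[Theorem 3]{OPV}. Here $m$ is the dimension of the algebraic variety defined by the $f_i$ in $N$-space.

As far as we know, the general bounds for $M$ and for the degrees all come from applying the algebraic Nullstellensatz to the differentiated system, which has $n(e+L+1)$ variables. They are therefore exponential in $L$. No better estimate of $L$ can make them polynomial in $d$, because some systems require $L\ge d^N/N!$ (Example \ref{ex:order}).

\medskip

We estimate the three quantities together. The following statement is Theorem \ref{thm:general} below.

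\begin{maintheorem}
Let $K$ be an ordinary differential field of characteristic $0$, let $n,e,d\ge1$ and put $N=n(e+1)$. Let $f_1,\dots,f_s\in K\{x_1,\dots,x_n\}$ have order at most $e$ and degree at most $d$. Let $f\neq0$ have order at most $e$ and vanish at all their common solutions in differential field extensions of $K$. Then \eqref{eq:cert} holds with
\[
L=M=(2N)^{2N^2}d^{\,N}\qquad\text{and}\qquad \deg\bigl(p_{ij}f_i^{(j)}\bigr)\le M(1+\deg f).
\]
\end{maintheorem}

Thus the bounds of the algebraic Nullstellensatz in $N$ variables remain valid for differential equations, up to a factor depending only on $N$. Neither $L$ nor $M$ depends on $\deg f$, and the coefficients need not be constant.

For all $n$ and $e$, the factor $d^N$ is optimal in each of the three bounds (Examples \ref{ex:exp}--\ref{ex:order}). The other factor cannot be removed, or even replaced by $2^{O(N)}$: there are first order quadratic systems in $5m$ unknowns that require $M\ge m^m$ (Theorem \ref{thm:super}). These systems are explicit, that is, they consist of a polynomial vector field and algebraic constraints. For explicit systems with constant coefficients we prove a matching bound $M\le(nd)^{O(n)}$ (Theorem \ref{thm:explicit}). We do not know whether a bound $(Nd)^{O(N)}$ holds for all systems.

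The proof lowers the dimension of the algebraic constraints step by step, as in \cite{DJS,OPV}, but it never replaces an ideal by its radical. We keep track of an algebraic cycle whose Chow equations, in the sense of Koll\'ar \cite{Ko99}, lie in the differentiated ideal. The use of cycles is modelled on Nesterenko's multiplicity estimates \cite{Ne}. It is also close in spirit to Binyamini's differential B\'ezout theorem \cite{Bi17}, which bounds numbers of solutions by an expression of the same shape as ours. The main new ingredient is a way of differentiating a product of arbitrarily many factors while multiplying the exponent by only $O(N)$. Over a valuation ring the loss is a factor $3$ (Lemma \ref{lem:product}), and the return to the original ring involves only the variables of order at most $e+1$ (Lemma \ref{lem:descent}).

Section \ref{sec:prelim} collects the algebraic tools and the notation. Section \ref{sec:explicit} treats explicit systems by a separate short argument. Section \ref{sec:main} proves the main estimate for homogeneous equations, and Section \ref{sec:general} deduces the general statement. Section \ref{sec:lower} contains the lower bounds.

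\section{Preliminaries}\label{sec:prelim}

All fields have characteristic $0$. In Sections \ref{sec:tools} and \ref{sec:chow} the field $K$ is algebraically closed.

\subsection{Tools from commutative algebra and algebraic geometry}\label{sec:tools}

Let $A$ be a polynomial ring in $k$ variables over $K$. A \emph{valuation on $A$} is a valuation $v$ of $\Frac A$ whose valuation ring $V$ contains $A$. For an ideal $\fa\subset A$, we write $v(\fa)$ for the least value of $v$ on $\fa$, and $\overline{\fa}$ for the integral closure of $\fa$. An element or an ideal \emph{vanishes in} an algebra if its image there is zero.

We use the valuative criterion and the Brian\c{c}on--Skoda theorem \cite[Chapters 6 and 13]{HS}, and a consequence of resolution of singularities \cite{Hi}.

\begin{proposition}\label{prop:BS}
An element $h\in A$ lies in $\overline{\fa}$ if and only if $v(h)\ge v(\fa)$ for every valuation $v$ on $A$. Moreover, $\overline{\fa^{j+k-1}}\subset\fa^j$ for all $j\ge1$.
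\end{proposition}

\begin{proposition}\label{prop:hironaka}
Given finitely many elements of $\Frac A$, there is a projective birational morphism $Y\to\operatorname{Spec}A$, with $Y$ smooth, such that each of them defines a morphism $Y\to\PP^1$. One has $H^0(Y,\OO_Y)=A$ and $H^i(Y,\OO_Y)=0$ for $i>0$.
\end{proposition}

The next lemma is a statement of Brian\c{c}on--Skoda type for an arbitrary $A$-algebra $B$. Its exponent does not depend on $B$. The idea of tensoring with the cohomology complex of a blow-up is taken from Ma, McDonald, R.G. and Schwede \cite{MMRS}.

\begin{lemma}\label{lem:descent}
Let $B$ be an $A$-algebra. Suppose that the ideal $\fb\subset A$ vanishes in $B\otimes_AV$ for the ring $V$ of every valuation on $A$. Then $\fb^{k+1}$ vanishes in $B$.
\end{lemma}

\begin{proof}
For each $V$, the ideal $\fb$ already vanishes in $B\otimes_AA'$ for some finitely generated $A$-subalgebra $A'\subset V$. The space of valuation rings is quasi-compact \cite[Theorem 10.5]{Ma}. Hence there are finitely many such subalgebras $A_1,\dots,A_l$ such that every $V$ contains one of them. Apply Proposition \ref{prop:hironaka} to their generators.

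Let $y\in Y$. Choose $V$ dominating $\OO_{Y,y}$, and $i$ with $A_i\subset V$. If $\phi$ is a generator of $A_i$, then either $\phi\in\OO_{Y,y}$, or $1/\phi$ lies in the maximal ideal of $\OO_{Y,y}$. The second case contradicts $\phi\in V$. So $A_i\subset\OO_{Y,y}$, and $\fb$ vanishes in $B\otimes_A\OO_{Y,y}$. It follows that $\fb$ vanishes in $B\otimes_A\OO_Y(U)$ for every affine open $U\subset Y$.

The complements of $k+1$ general hyperplane sections form an affine cover of $Y$. By Proposition \ref{prop:hironaka}, its \v{C}ech complex gives an exact sequence of $A$-modules
\[
0\to A\to C^0\to\cdots\to C^k\to0 .
\]
Each $C^i$ is an $A$-algebra and $\Tor^A_j(B,C^i)$ is a module over $B\otimes_AC^i$. Therefore $\fb$ annihilates $\Tor^A_j(B,C^i)$ for all $i,j$.

Let $Z^i\subset C^i$ be the module of cocycles, so that $Z^0=A$ and $Z^k=C^k$. The exact sequences
\[
\Tor^A_{j+1}(B,Z^{i+1})\to\Tor^A_j(B,Z^i)\to\Tor^A_j(B,C^i)
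\]
show, by descending induction on $i$, that $\fb^{k+1-i}$ annihilates $\Tor^A_j(B,Z^i)$ for all $j$. Take $i=j=0$.
\end{proof}

The last tool is a standard application of multiplier ideals.

\begin{lemma}\label{lem:nadel}
Let $R=K[z_0,\dots,z_N]$, and let $\fq$ be a homogeneous prime other than $0$ and $(z_0,\dots,z_N)$. If $\fq$ is minimal over an ideal generated by forms of degree at most $t$, then $\fq R_\fq$ is generated by forms of degree $Nt$.
\end{lemma}

\begin{proof}
Let $\fb$ be the ideal sheaf on $\PP^N$ generated by the given forms, and let $Z\subset\PP^N$ be the variety of $\fq$. Take a log resolution $\mu:Y\to\PP^N$ of $\fb$, and write $\fb\OO_Y=\OO_Y(-\sum a_iG_i)$ and $K_{Y/\PP^N}=\sum k_iG_i$. Since $Z$ is a component of the zero set of $\fb$, a divisor with $a_i>0$ and $\mu(G_i)\supset Z$ has $\mu(G_i)=Z$. Let $c$ be the minimum of $(k_i+1)/a_i$ over these divisors. This is the log canonical threshold of $\fb$ at the generic point of $Z$, so $c\le\operatorname{codim}Z\le N$.

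Consider the multiplier ideal $\mathcal J=\mu_*\OO_Y\bigl(\sum(k_i-\lfloor ca_i\rfloor)G_i\bigr)$. The divisors just described have coefficient at least $-1$, with equality for one of them. So the stalk of $\mathcal J$ at the generic point of $Z$ is the maximal ideal.

As $\fb(t)$ is globally generated, Nadel's vanishing theorem \cite[\S9.4]{La} gives $H^i(\PP^N,\mathcal J(j))=0$ for $i>0$ and $j+N+1>ct$. This applies to $j=Nt-i$ for $1\le i\le N$. By Mumford's theorem \cite[\S1.8]{La}, $\mathcal J(Nt)$ is globally generated, and its sections are the required forms.
\end{proof}

\subsection{Chow equations}\label{sec:chow}

Keep $R=K[z_0,\dots,z_N]$. Let $\Omega$ be an algebraic closure of $\Frac R$, and regard $z=(z_0,\dots,z_N)$ as a point of $\Omega^{N+1}$. By a \emph{cone} we mean the variety $Z\subset K^{N+1}$ of a homogeneous prime $\fp$, with $1\le\dim Z\le N$.

Let $r=\dim Z$ and $D=\deg Z$. A linear map $\pi:K^{N+1}\to K^r$ is \emph{admissible} if $Z\cap\ker\pi=0$. It is then finite of degree $D$ on $Z$. So the generic point $\pi(z)$ has exactly $D$ preimages $p_1,\dots,p_D\in Z(\Omega)$, and their coordinates are integral over $K[\pi(z)]$. For a linear form $\ell$, define $P_{\pi,\ell,m}\in R$ by
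\[
\prod_{j=1}^D\bigl(T+\ell(z-p_j)\bigr)=\sum_{m=0}^DP_{\pi,\ell,m}\,T^m .
\]
Let $\fc_m(Z)$ be the ideal generated by the $P_{\pi,\ell,m}$ for all $\pi$ and $\ell$, and put $\fc(Z)=\fc_0(Z)$. Note that $\fc_D(Z)=R$.

The form $P_{\pi,\ell,0}$ has degree $D$ and is the pull-back of an equation of the divisor $(\pi,\ell)_*Z$ in $K^{r+1}$. Thus $\fc(Z)$ is the ideal of Chow equations of $Z$ \cite[\S4]{Ko99}. The coefficients of $P_{\pi,\ell,0}$ can be read from the Chow form of $Z$, and they are regular functions of $(\pi,\ell)$. If $Z$ is a hypersurface, then $\fc(Z)=\fp$.

A \emph{cycle} is a finite, possibly empty, sum $\cZ=\sum Z_i$ of cones of the same dimension, with repetitions allowed. We put $\fc(\cZ)=\prod\fc(Z_i)$. If $r\ge2$ and $\Delta\notin\fp$ is a form, then $Z\cdot\Delta$ denotes the divisor of $\Delta$ on $Z$. It is a cycle of dimension $r-1$ and degree $D\deg\Delta$.

The following lemma is a variant of results in \cite[\S\S4--5]{Ko99}, where the case $m=D$ of part (a) is attributed to Amoroso.

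\begin{lemma}\label{lem:chow}
Let $v$ be a valuation on $R$.
\begin{enumerate}
\item[(a)] For $0\le m\le D$ we have $m\,v(\fp)+v(\fc_m(Z))\ge v(\fc(Z))$.
\item[(b)] If $r\ge2$ and $\Delta\notin\fp$ is a form, there is $m$ with $0\le m\le D$ such that $m\,v(\Delta)+v(\fc_m(Z))\le v(\fc(Z\cdot\Delta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $v$ to $\Omega$. Given an admissible $\pi$, let $\rho_j$ be the least value of a coordinate of $z-p_j$. The coordinates of $z$ and $p_j$ have nonnegative values, so
\begin{equation}\label{eq:lip}
v\bigl(h(z)-h(p_j)\bigr)\ge\rho_j\qquad\text{for all }h\in R.
\end{equation}
For $\ell$ outside finitely many proper subspaces we have $v(\ell(z-p_j))=\rho_j$ for all $j$. Call such an $\ell$ general.

(a) Fix $\pi$. By \eqref{eq:lip}, $v(\fp)\ge\rho_j$ for every $j$. Each $P_{\pi,\ell,m}$ is a sum of products of $D-m$ of the factors $\ell(z-p_j)$. Hence $m\,v(\fp)+v(P_{\pi,\ell,m})\ge\sum_j\rho_j$ for every $\ell$. The sum on the right is the value of $P_{\pi,\ell,0}$ for general $\ell$, so it is at least $v(\fc(Z))$.

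(b) Write $Z\cdot\Delta=\sum W_i$. Write $\pi=(\pi',\ell')$, where $\pi'$ maps to $K^{r-1}$. For $\pi$ in a dense open set, $\pi$ is admissible for $Z$ and $\pi'$ is admissible for every $W_i$. Let $Q_i$ be the Chow equation of $W_i$ attached to $(\pi',\ell')$. The forms of degree $\deg W_i$ with value greater than $v(\fc(W_i))$ make up a linear subspace that does not contain all the Chow equations of $W_i$. So we may choose $\pi$ with $v(Q_i)=v(\fc(W_i))$ for all $i$.

The product $\prod Q_i$ is the pull-back of an equation of the divisor $\pi_*(Z\cdot\Delta)$ in $K^r$. The same is true of the norm $\prod_j\Delta(p_j)$, by \cite[Proposition 1.4]{Fu}. Together with \eqref{eq:lip}, this gives
\[
v(\fc(Z\cdot\Delta))=\sum_jv(\Delta(p_j))\ge\sum_j\min\{\rho_j,v(\Delta)\}.
\]
Let $m$ be the number of indices with $\rho_j\ge v(\Delta)$, and let $\ell$ be general. Among the products that make up $P_{\pi,\ell,m}$, the one omitting these $m$ indices has strictly smaller value than all others. Hence the last sum equals $m\,v(\Delta)+v(P_{\pi,\ell,m})$.
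\end{proof}

\subsection{Notation from differential algebra}

Let $K$ be a field with a derivation, and let $\bx=x_1,\dots,x_n$. The ring $K\{\bx\}$ is the polynomial ring in the variables $x_i^{(j)}$, $j\ge0$. Its derivation extends that of $K$ and sends $x_i^{(j)}$ to $x_i^{(j+1)}$. For a finite family $\bff$, we denote by $\bff^{[L]}$ the family of its derivatives of orders $0,\dots,L$, and by $[\bff]$ the ideal generated by all its derivatives.

By the differential Nullstellensatz, $f$ vanishes at all solutions of $\bff=0$ in differential field extensions of $K$ if and only if $f\in\sqrt{[\bff]}$.

\begin{remark}\label{rem:closure}
In proving bounds for \eqref{eq:cert} we may assume that $K$ is algebraically closed. Indeed, the derivation extends to $\overline K$. An identity \eqref{eq:cert} over $\overline K$ yields one over $K$, with the same bounds, when a $K$-linear projection $\overline K\to K$ is applied to the coefficients of the $p_{ij}$.
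\end{remark}

\section{The case of explicit systems}\label{sec:explicit}

In this section $K$ is a field of constants, and $\bff$ is the family
\begin{equation}\label{eq:explicit}
\dot x_1-\xi_1(\bx),\ \dots,\ \dot x_n-\xi_n(\bx),\quad g_1(\bx),\ \dots,\ g_s(\bx),
\end{equation}
where the $\xi_i,g_i\in K[\bx]$ have degree at most $d\ge1$. Here an order bound $(nd)^{O(n)}$ follows from the multiplicity estimates of Gabrielov \cite{Ga} and Binyamini \cite{Bi16}. The algebraic Nullstellensatz in $K[\bx]$ then gives $M\le(nd)^{O(n^2)}$. We improve this as follows.

\begin{theorem}\label{thm:explicit}
Let $\bff$ be as in \eqref{eq:explicit}, and let $f\in\sqrt{[\bff]}$ have order at most $1$. Then $f^M\in(\bff^{[M]})$ for $M=(n+1)^{n+2}d^{\,n+1}$.
\end{theorem}

Following the strategy of Ein and Lazarsfeld \cite{EL}, we bound the multiplicities of the exceptional divisors of a blow-up. The observation is that, for an ideal stable under a derivation, these divisors are visible on the first few derivatives.

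\begin{lemma}\label{lem:rees}
Let $\partial$ be a $K$-derivation of $A=K[z_1,\dots,z_k]$. Let $J$ be the ideal generated by all $\partial^jg_i$, $j\ge0$, for some $g_1,\dots,g_s\in A$. Let $D\ge1$ satisfy $\deg\partial^jg_i\le D$ for all $i$ and all $j<k$. Then $h^{kD^k}\in J$ for every $h\in\sqrt J$.
\end{lemma}

\begin{proof}
We may assume that $K$ is algebraically closed and that $0\ne J\ne A$. Let $u$ be an indeterminate. The ring $\cR=A[u,J/u]$ is a finitely generated domain of dimension $k+1$, and $\partial$ extends to it with $\partial u=0$. Let $\cR'$ be its normalization. Let $P\ni u$ be a prime of height one in $\cR'$, and let $v$ be its valuation, with value group $\mathbb Z$.

The field $\kappa=\Frac(\cR/(P\cap\cR))$ has transcendence degree $k$ over $K$, so $P\cap\cR$ is minimal over $u\cR$. In characteristic $0$, minimal primes of a differential ideal are differential. Hence $\partial$ acts on $\kappa$.

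Let $\kappa_j\subset\kappa$ be generated over $K$ by the classes of the $z_i$ and of the $\partial^lg_i/u$ with $l<j$. Then $\partial\kappa_j\subset\kappa_{j+1}$. If $\kappa_{j+1}$ is algebraic over $\kappa_j$, the algebraic closure of $\kappa_j$ in $\kappa$ is stable under $\partial$ and contains $\kappa_1$, so it equals $\kappa$. The transcendence degree of $\kappa_j$ therefore increases strictly until it reaches $k$.

Consequently, among the $z_i$ and the $\partial^lg_i/u$ with $l<k$, there are $\theta_1,\dots,\theta_k$ whose classes are algebraically independent. Every nonzero polynomial in the $\theta_i$ over $K$ has value $0$. So $u,\theta_1,\dots,\theta_k$ are algebraically independent, and the value group of $K(u,\theta)$ is $\mathbb Zv(u)$. A ramification index is at most the degree of the field extension. B\'ezout's inequality over $K(u)$ then gives
\[
v(u)\le[K(u,z):K(u,\theta)]\le D^k .
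\]

Since $J\subset P$, we have $v(h)\ge1$. This holds for every $P$, so $h^{D^k}/u\in\cR'$. In other words, $h^{D^k}\in\overline J$. By Proposition \ref{prop:BS}, $h^{kD^k}\in\overline{J^k}\subset J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Let $\xi=\sum\xi_i\,\partial/\partial x_i$. For $g\in K[\bx]$ we have $g^{(j)}\equiv\xi^jg$ modulo the derivatives of order less than $j$ of the $\dot x_i-\xi_i$. We may therefore assume $f\in K[\bx]$. Substituting $\xi^jx_i$ for $x_i^{(j)}$ shows that a power of $f$ lies in the ideal of $K[\bx]$ generated by all $\xi^jg_i$.

Apply Lemma \ref{lem:rees} to $A=K[\bx,\sigma]$ and $\partial=\sigma\xi$, where $\sigma$ is a new variable. The polynomial $\partial^jg_i=\sigma^j\xi^jg_i$ has degree at most $(j+1)d$, so we may take $k=n+1$ and $D=(n+1)d$. As $\sigma f\in\sqrt J$, we get $(\sigma f)^M\in J$. Comparing coefficients of $\sigma^M$ expresses $f^M$ as a combination of the $\xi^jg_i$ with $j\le M$. These lie in $(\bff^{[M]})$.
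\end{proof}

\section{The main case: homogeneous systems}\label{sec:main}

Let $K$ be an algebraically closed field with an arbitrary derivation. Let $n,e,d\ge1$ and $N=n(e+1)$, so that $N\ge n+1\ge2$. Adjoin a variable $x_0$ with $\dot x_0=0$, and consider the rings
\[
R=K[x_0,\bx^{[e]}]\ \subset\ R_1=K[x_0,\bx^{[e+1]}]\ \subset\ S=K[x_0]\{\bx\}.
\]
The ring $R$ has $N+1$ variables, and $R_1$ has $N+n+1\le2N$. All variables have degree $1$, so the derivation preserves the grading.

Fix nonzero forms $\bF=F_1,\dots,F_s$ of degree $d$ in $R$, and put
\[
\ft=\sqrt{[\bF]}\cap R,\qquad B_L=S/(\bF^{[L]}).
\]
The ideal $\ft$ is contained in the ideal $\fm$ generated by the variables of $R$. The goal of this section is the following result.

\begin{theorem}\label{thm:hom}
We have $\ft^M\subset(\bF^{[L]})$ for $L=M=(2N)^{2N^2}d^N$.
\end{theorem}

\subsection{Differentiating a product}

If $y_1\cdots y_q=0$ in a differential $\Q$-algebra, then $\dot y_1\cdots\dot y_q$ is nilpotent. Ideals generated by derivatives of a product were studied by Pogudin \cite{Po}. We need an index of nilpotency that does not depend on $q$, and we obtain one over a valuation ring.

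\begin{lemma}\label{lem:product}
Let $V$ be a valuation ring and $B$ a $V$-algebra. For $1\le i\le q$, let
\[
Y_i=a_i+b_iT+T^2h_i(T)\in B[T],\qquad a_i,b_i\in V,\quad h_i\in B[T].
\]
Let $c_i$ generate the ideal $(a_i,b_i)$ of $V$, and put $c=c_1\cdots c_q$. If $Y_1\cdots Y_q\equiv0\pmod{T^{5q}}$, then $c^3$ vanishes in $B$.
\end{lemma}

\begin{proof}
We may assume $c\ne0$ in $V$. Modulo a prime of $B$ not containing $c$, the product of the $Y_i$ would have order at most $q$ at $T=0$. So there is no such prime, and $c$ is nilpotent in $B$. It is therefore enough to prove $c^3\in c^4B$. Replacing $B$ by $B/c^4B$, we assume that $c^4$ vanishes in $B$.

Let $v$ be the valuation of $V$, and let
\[
G=\{\,i:\ q\,v(a_i)\ge 2q\,v(b_i)+v(c)\,\}.
\]
For $i\in G$ we have $v(b_i)=v(c_i)$ and $a_i=b_i^2u_i$, where $u_i\in V$ and $u_i^q\in cV$. Let $\eta$ generate the ideal of $V$ spanned by these $u_i$. Then $\eta^q\in cV$, so $\eta^{4q}$ vanishes in $B$.

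Let $i\in G$. We have $Y_i(b_iX)=b_i^2\bigl(u_i+X+X^2h_i(b_iX)\bigr)$. The ideal $\eta B$ is nilpotent, so by Hensel's lemma the polynomial in parentheses has a root $\gamma_i\in\eta B$. Thus $\alpha_i=b_i\gamma_i$ is a root of $Y_i$, and
\[
Y_i=(T-\alpha_i)\,Q_i(T),\qquad Q_i(0)=b_i+\alpha_ih_i(\alpha_i)=b_i\bigl(1+\gamma_ih_i(\alpha_i)\bigr).
\]
The last factor is a unit.

Every product of $4q$ of the $\alpha_i$ is zero. Expanding geometric series, we see that $\prod_{i\in G}(T-\alpha_i)$ has an inverse in $B[T,T^{-1}]$ involving only powers $T^{-j}$ with $j\le5q-1$. So this product divides $T^{5q-1}$ in $B[T]$. The hypothesis now gives
\[
T^{5q-1}\prod_{i\in G}Q_i\prod_{i\notin G}Y_i\equiv0\pmod{T^{5q}} .
\]
Hence the element $\omega=\prod_{i\in G}b_i\prod_{i\notin G}a_i$ of $V$ vanishes in $B$.

For $i\notin G$ we have $q\,v(a_i)\le2q\,v(c_i)+v(c)$. This follows from the definition of $G$ if $v(c_i)=v(b_i)$, and it is clear if $v(c_i)=v(a_i)$. Summing over all $i$, we get $q\,v(\omega)\le2q\,v(c)+q\,v(c)$. So $\omega$ divides $c^3$ in $V$.
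\end{proof}

\begin{corollary}\label{cor:product}
Let $y_1,\dots,y_q\in R$ satisfy $y_1\cdots y_q\in(\bF^{[L]})$. Let $v$ be a valuation on $R_1$, with ring $V$, and let $\fa\subset R$ be an ideal with
\[
v(\fa)\ge\sum_{i=1}^q\min\{v(y_i),v(\dot y_i)\}.
\]
Then $\fa^3$ vanishes in $B_{L'}\otimes_{R_1}V$ for every $L'\ge L+5q$.
\end{corollary}

\begin{proof}
Put $Y_i=\sum_{j<5q}y_i^{(j)}T^j/j!$, with coefficients in $B=B_{L'}\otimes_{R_1}V$. Its first two coefficients $y_i,\dot y_i$ come from $R_1\subset V$. For $j<5q$, the coefficient of $T^j$ in $\prod Y_i$ is $(y_1\cdots y_q)^{(j)}/j!$, which vanishes in $B$. Apply Lemma \ref{lem:product}.
\end{proof}

\subsection{New constraints of low degree}

\begin{definition}
A homogeneous prime $\fp\subset R$, or its cone, is \emph{spurious} if $\ft\not\subset\fp$. We denote by $\fp^{[1]}$ the ideal of $R_1$ generated by all $g$ and $\dot g$ with $g\in\fp$.
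\end{definition}

The ideal $\fm$ is not spurious. A homogeneous prime contained in a spurious one is spurious. The next lemma is a quantitative form of the usual reason why prolongation lowers the dimension (compare \cite{DJS,OPV}).

\begin{lemma}\label{lem:minor}
Let $\fq$ be a spurious prime containing $\bF$. Suppose that $\fq R_\fq$ is generated by forms $g_1,\dots,g_l$ of degree $t$. Then there is a form $\Delta\in\fq^{[1]}\cap R$ with $\Delta\notin\fq$ and $1\le\deg\Delta\le N(t-1)+1$.
\end{lemma}

\begin{proof}
Write $\dot g_i=b_i+\sum_{j=1}^na_{ij}x_j^{(e+1)}$, where $a_{ij},b_i\in R$ are forms of degrees $t-1$ and $t$. Let $\kappa=\Frac(R/\fq)$.

Suppose that the linear system $b_i+\sum_ja_{ij}X_j=0$ has a solution in $\kappa^n$. For $h\in R$, substitute this solution for $\bx^{(e+1)}$ in $\dot h$ and reduce modulo $\fq$. This defines a derivation $R\to\kappa$ that kills every $g_i$. Its extension to $R_\fq$ kills $\fq R_\fq$, and so it induces a derivation of $\kappa$. With this derivation, the map $R\to\kappa$ extends to a differential homomorphism $S\to\kappa$. The kernel is a differential prime that contains $\bF$ and meets $R$ in $\fq$. Hence $\ft\subset\fq$, a contradiction.

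Let $\rho\le n$ be the rank of $(a_{ij})$ over $\kappa$. Since the system has no solution, the augmented matrix has a minor $\Delta\notin\fq$ of size $\rho+1$ that involves the column $(b_i)$. Replacing this column by $(\dot g_i)$ gives an element of $\fq^{[1]}$. That element differs from $\Delta$ by a combination of minors of $(a_{ij})$ of size $\rho+1$, and these lie in $\fq$. So $\Delta\in\fq^{[1]}$. Finally, $\deg\Delta=(\rho+1)(t-1)+1$ and $\rho+1\le N$.
\end{proof}

In fact the degree of $\Delta$ can be bounded independently of the prime. The argument by increasing heights parallels one used by Nesterenko for vector fields \cite{Ne}. Put
\[
\delta=N^{2N}d.
\]

\begin{proposition}\label{prop:uniform}
For every spurious prime $\fp$ containing $\bF$, there is a form $\Delta\in\fp^{[1]}\cap R$ with $\Delta\notin\fp$ and $1\le\deg\Delta\le\delta$.
\end{proposition}

\begin{proof}
Suppose that there is no such form. For $0\le j\le N$, let $\fb_j$ be the ideal generated by the forms in $\fp$ of degree at most $N^{2j}d$.

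Let $j<N$, and let $\fq\subset\fp$ be a minimal prime of $\fb_j$. It is homogeneous, spurious and contains $\bF$. Lemmas \ref{lem:nadel} and \ref{lem:minor} give a form $\Delta\in\fq^{[1]}\cap R$, not in $\fq$, of positive degree at most $N^{2j+2}d\le\delta$. Since $\fq^{[1]}\subset\fp^{[1]}$, our assumption forces $\Delta\in\fp$. So $\Delta\in\fb_{j+1}$, and $\fb_{j+1}\not\subset\fq$.

It follows that the height of $\fb_jR_\fp$ increases strictly with $j$. As $\fb_0\ne0$, the height of $\fb_NR_\fp$ is at least $N+1$. This is impossible, because $\fp\ne\fm$.
\end{proof}

\subsection{Lowering the dimension}

\begin{definition}
We say that $\cH(r,w,L)$ holds if there are an integer $E\ge0$ and a cycle $\cZ$ of dimension $r$ such that
\[
E+\deg\cZ\le w\qquad\text{and}\qquad\overline{\ft^E\,\fc(\cZ)}\subset(\bF^{[L]}).
\]
Here $w\ge1$, and the integral closure is taken in $R$.
\end{definition}

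We may always assume that all cones of $\cZ$ are spurious. Indeed, if the ideal of a cone $Z$ of degree $D$ contains $\ft$, then Lemma \ref{lem:chow}(a) with $m=D$ gives $\ft^D\subset\overline{\fc(Z)}$. So we can delete $Z$ and add $D$ to $E$.

\begin{lemma}\label{lem:step}
If $r\ge2$, then $\cH(r,w,L)$ implies $\cH(r-1,\,9N\delta w,\,L+10w)$.
\end{lemma}

\begin{proof}
Take $E$ and $\cZ=\sum Z_i$ as in the definition, where the ideals $\fp_i$ of the $Z_i$ are spurious. If $\bF\not\subset\fp_i$, let $\Delta_i$ be a member of $\bF$ outside $\fp_i$. Otherwise take $\Delta_i\in\fp_i^{[1]}$ from Proposition \ref{prop:uniform}. Put
\[
\cZ'=\sum_iZ_i\cdot\Delta_i,\qquad\fa=\ft^E\fc(\cZ'),\qquad B=B_{L+10w}.
\]
The cycle $\cZ'$ has dimension $r-1$, and $E+\deg\cZ'\le\delta w$.

Let $v$ be a valuation on $R_1$, with ring $V$. We claim that $\fa^3$ vanishes in $B\otimes_{R_1}V$. By Lemma \ref{lem:chow}(b), there are integers $0\le m_i\le\deg Z_i$ and an element $y\in\ft^E\prod_i\fc_{m_i}(Z_i)$ with
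\begin{equation}\label{eq:value}
v(y)+\sum_im_i\,v(\Delta_i)\le v(\fa).
\end{equation}

Suppose first that $m_i>0$ for some $i$ such that $\Delta_i$ is a member of $\bF$. Then $\fa\subset\Delta_iV$, and the claim is clear.

Otherwise $\Delta_i\in\fp_i^{[1]}$ whenever $m_i>0$. For each such $i$ there is $g_i\in\fp_i$ with $\min\{v(g_i),v(\dot g_i)\}\le v(\Delta_i)$. Lemma \ref{lem:chow}(a), applied to all valuations on $R$, shows that
\[
y\prod_ig_i^{m_i}\ \in\ \ft^E\prod_i\fp_i^{m_i}\fc_{m_i}(Z_i)\ \subset\ \overline{\ft^E\fc(\cZ)}\ \subset\ (\bF^{[L]}).
\]
This product has $1+\sum m_i\le2w$ factors. The claim follows from \eqref{eq:value} and Corollary \ref{cor:product}.

The ideal $\fa$ and the algebra $B$ do not depend on $v$. Lemma \ref{lem:descent}, with $A=R_1$, therefore gives $\fa^{3(2N+1)}\subset(\bF^{[L+10w]})$. By Proposition \ref{prop:BS} in $R$,
\[
\overline{\fa^{9N}}\subset\fa^{8N}\subset\fa^{6N+3}\subset(\bF^{[L+10w]}).
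\]
Since $\fa^{9N}=\ft^{9NE}\fc(9N\cZ')$, the lemma follows.
\end{proof}

When the cones are lines, a further intersection would cost an extra factor $d$. We avoid this by a direct argument.

\begin{lemma}\label{lem:last}
If $\cH(1,w,L)$ holds and $w\ge d$, then $\ft^{9Nw}\subset(\bF^{[L+10w]})$.
\end{lemma}

\begin{proof}
Now the spurious primes $\fp_i$ are ideals of lines, and they are generated by linear forms. Lemma \ref{lem:chow}(a) with $m=D=1$ gives $\ft^E\prod\fp_i\subset(\bF^{[L]})$.

Let $v$ be a valuation on $R_1$, with ring $V$, and put $\mu=v(\fm)\le v(\ft)$. By Lemma \ref{lem:descent} and the inequality $3(2N+1)\le9N$, it suffices to show that $\ft^{3w}$ vanishes in $B_{L+10w}\otimes_{R_1}V$.

Suppose that $F_j\notin\fp_i$ and $v(\fp_i)>\mu$ for some $i,j$. Choose a linear form $\ell\notin\fp_i$. Then $\fm=(\fp_i,\ell)$, so $v(\ell)=\mu$. Modulo $\fp_i\fm^{d-1}$, the form $F_j$ is a nonzero scalar multiple of $\ell^d$. Hence $v(F_j)=d\mu\le v(\ft^w)$. So $\ft^w\subset F_jV$, and we are done.

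Otherwise $v(\fp_i^{[1]})\le\mu$ for every $i$. If $\bF\not\subset\fp_i$, this holds because $v(\fp_i)\le\mu$. If $\bF\subset\fp_i$, Lemma \ref{lem:minor} with $t=1$ gives a linear form of $R$ in $\fp_i^{[1]}$ but not in $\fp_i$, and so $\fm\subset\fp_i^{[1]}$.

Choose $g_i\in\fp_i$ with $\min\{v(g_i),v(\dot g_i)\}\le\mu$, and $y\in\ft^E$ with $v(y)=E\,v(\ft)$. Corollary \ref{cor:product} applies to the product $y\prod g_i$, which has at most $2w$ factors, and to $\fa=\ft^w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
If $\cZ$ is the divisor of $F_1$, then $\fc(\cZ)=(F_1)$, and this ideal is integrally closed. So $\cH(N,d,0)$ holds. Put $w_j=(9N\delta)^jd$. Apply Lemma \ref{lem:step} $N-1$ times, and then Lemma \ref{lem:last}. We obtain $\ft^{M_0}\subset(\bF^{[L_0]})$ with
\[
M_0=9Nw_{N-1},\qquad L_0=10(w_0+\dots+w_{N-1})\le20\,w_{N-1}.
\]
Since $N\ge2$, both numbers are at most
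\[
10N\,w_{N-1}=10\cdot9^{N-1}N^{2N^2-N}d^N\le(2N)^{2N^2}d^N.\qedhere
\]
\end{proof}

\section{The general case}\label{sec:general}

Theorem \ref{thm:hom} includes the hyperplane $x_0=0$, and so it also controls the degrees in the affine setting.

\begin{theorem}\label{thm:general}
Let $K$ be an ordinary differential field of characteristic $0$, let $n,e,d\ge1$ and put $N=n(e+1)$. Let $\bff=f_1,\dots,f_s\in K[\bx^{[e]}]$ have degree at most $d$, and put $L=M=(2N)^{2N^2}d^N$. For every nonzero $f\in\sqrt{[\bff]}\cap K[\bx^{[e]}]$ there are $p_{ij}\in K[\bx^{[e+L]}]$ with
\[
f^M=\sum_{i=1}^s\sum_{j=0}^Lp_{ij}\,f_i^{(j)},\qquad\deg\bigl(p_{ij}f_i^{(j)}\bigr)\le M(1+\deg f).
\]
\end{theorem}

\begin{proof}
By Remark \ref{rem:closure} we may assume that $K$ is algebraically closed. We may also assume that no $f_i$ is zero. Define the forms
\[
F_i=x_0^d\,f_i(\bx^{[e]}/x_0),\qquad F=x_0^{1+\deg f}f(\bx^{[e]}/x_0).
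\]
Since $\dot x_0=0$, the substitution $x_i^{(j)}\mapsto x_i^{(j)}/x_0$ commutes with the derivation. Apply it to a representation of a power of $f$ in $[\bff]$, and clear denominators. This shows that $F\in\ft$.

Theorem \ref{thm:hom} gives $F^M=\sum_i\sum_{j\le L}P_{ij}F_i^{(j)}$ in $S$. The $F_i^{(j)}$ are homogeneous, so we may take every term to be homogeneous of degree $M(1+\deg f)$. Now set $x_0=1$, and set the variables of order greater than $e+L$ equal to $0$.
\end{proof}

Taking $f=1$ gives the weak form.

\begin{corollary}\label{cor:weak}
With the same notation, the system $\bff=0$ has no solution in any differential field extension of $K$ if and only if $1=\sum_{i,j}p_{ij}f_i^{(j)}$, where the orders $j$ and the degrees of all terms are at most $(2N)^{2N^2}d^N$.
\end{corollary}

In \cite{DJS}, consistency is decided by solving a linear system for the coefficients of the $p_{ij}$. Corollary \ref{cor:weak} reduces the size of that system from triply to doubly exponential in $N$.

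\section{Optimality of the bounds}\label{sec:lower}

All systems in this section have coefficients in $\Q$.

\subsection{The dependence on the degree}

Fix $n,e\ge1$ and $d\ge2$. Split $\{1,\dots,N\}$ into blocks $I_1,\dots,I_n$ of size $e+1$. Given distinct integers $\lambda_1,\dots,\lambda_N$, the Vandermonde systems
\[
x_i^{(j)}=\sum_{k\in I_i}\lambda_k^j\,y_k\qquad(1\le i\le n,\ 0\le j\le e)
\]
define a basis $y_1,\dots,y_N$ of the linear forms in $\bx^{[e]}$. Give $\Q[\tau,\tau^{-1}]$ the derivation $\tau\,d/d\tau$. The differential homomorphism
\[
\varphi:\Q\{\bx\}\to\Q[\tau,\tau^{-1}],\qquad x_i\mapsto\sum_{k\in I_i}\tau^{\lambda_k},
\]
sends $y_k$ to $\tau^{\lambda_k}$.

The first two examples are classical algebraic ones; the second is due to Masser and Philippon (see \cite{Br}). In the coordinates $y_k$ their lower bounds survive any number of differentiations. The third adapts the approximation idea of \cite[Proposition 1]{OPV}.

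\begin{example}[The exponent]\label{ex:exp}
Let $\lambda_k=d^{k-1}$. Let $\bff$ consist of $y_N^d$ and the $y_{k+1}-y_k^d$ for $k<N$. Then $y_1\in\sqrt{[\bff]}$, while $\varphi(y_1)=\tau$ and $\varphi([\bff])\subset\tau^{d^N}\Q[\tau]$. So $y_1^M\in[\bff]$ forces $M\ge d^N$.
\end{example}

\begin{example}[The degrees]\label{ex:deg}
Let $\lambda_1=-1$ and $\lambda_k=(d-1)d^{k-2}$ for $k\ge2$. Let $\bff$ consist of $1-y_1^{d-1}y_2$, $y_N^d$ and the $y_{k+1}-y_k^d$ for $2\le k<N$. This system is inconsistent. Every $\varphi(f_i^{(j)})$ vanishes at $\tau=0$ to order at least $(d-1)d^{N-1}$, and every $\varphi(x_i^{(j)})$ has at most a simple pole there. So in any identity $1=\sum p_{ij}f_i^{(j)}$, some $p_{ij}$ has degree at least $d^N-d^{N-1}$.
\end{example}

\begin{example}[The order]\label{ex:order}
Let $\lambda_k=d^{k-1}$ and $m=\binom{N+d-1}{N}$. Under $\varphi$, the $m$ monomials in the $y_k$ of degree less than $d$ become distinct powers of $\tau$. By a Vandermonde determinant, these powers form a basis of $\Q[\tau]/(\tau-1)^m$. From each monomial of degree $d$, subtract the polynomial of lower degree with the same image in this ring. Let $\bff$ be the resulting family.

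The algebra $\Q[\bx^{[e]}]/(\bff)$ has dimension at most $m$, so it is isomorphic to $\Q[\tau]/(\tau-1)^m$. The only algebraic zero of $\bff$ is therefore $y=(1,\dots,1)$. At this point $x_1=e+1$ and $\dot x_1\ne0$, so the differential system is inconsistent. But $\varphi$ followed by evaluation at $\tau=1$ kills $\bff^{[m-1]}$. Hence $1\in(\bff^{[L]})$ forces $L\ge m\ge d^N/N!$.
\end{example}

\subsection{The dependence on the number of unknowns}

\begin{theorem}\label{thm:super}
For every $m\ge2$ there is an explicit system $\bff$ of degree $2$ in $5m$ unknowns, one of which, $u_1$, satisfies $u_1\in\sqrt{[\bff]}$ and $u_1^{m^m-1}\notin[\bff]$.
\end{theorem}

\begin{proof}
The unknowns are $u_j,a_j,b_j,t_j,w_j$ for $1\le j\le m$. Put $t_0=1$ and $u_{m+1}=0$. For rational numbers $\beta_1,\dots,\beta_m$ to be chosen below, consider the system
\begin{gather*}
\dot u_j=\dot a_j=\dot b_j=0,\qquad\dot t_j=j\,t_{j-1},\qquad\dot w_j=-w_j^2,\\
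t_j=t_1t_{j-1},\qquad(t_1-u_j)\,w_j=1,\\
\sum_j(t_m-u_{j+1})\,w_j=\sum_ja_jt_{j-1},\qquad
\sum_j\beta_j(t_m-u_{j+1})\,w_j=\sum_jb_jt_{j-1}.
\end{gather*}

Take a solution in a differential field. The element $t=t_1$ has derivative $1$, so it is transcendental over the constants. Also $t_j=t^j$ and $w_j=1/(t-u_j)$. The last two equations say that two rational functions of $t$, with constant coefficients, are polynomials. Their residues vanish, so for every constant $\alpha$,
\begin{equation}\label{eq:res}
\sum_{j:\,u_j=\alpha}(\alpha^m-u_{j+1})=0,\qquad\sum_{j:\,u_j=\alpha}\beta_j(\alpha^m-u_{j+1})=0 .
\end{equation}

Fix which of the $u_j$ are equal, and let $\alpha_1,\dots,\alpha_q$ be their distinct values. The first condition in \eqref{eq:res} expresses each $\alpha_i^m$ as a fixed $\Q$-linear form in $\alpha_1,\dots,\alpha_q$. Since $m\ge2$, these equations define a finite-dimensional $\Q$-algebra. So the first condition confines $(u_1,\dots,u_m)$ to a finite subset of $\overline\Q^{\,m}$, which does not depend on $\beta$.

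Consider a point of this subset at which $u_j^m\ne u_{j+1}$ for some $j$. The second condition, with $\alpha=u_j$, is then a nontrivial linear equation for $\beta$. Choose $\beta\in\Q^m$ outside these finitely many hyperplanes. Then every solution satisfies $u_j^m=u_{j+1}$ for all $j$. As $u_{m+1}=0$, it has $u_1=0$. Thus $u_1\in\sqrt{[\bff]}$.

Now take the ring $\Q(t)[\tau]/(\tau^{m^m})$ with the derivation $\partial/\partial t$. Put $u_j=\tau^{m^{j-1}}$, $t_j=t^j$ and $w_j=(t-u_j)^{-1}$. Then $u_j^m=u_{j+1}$ for all $j\le m$, and so
\[
(t_m-u_{j+1})\,w_j=\sum_{k=1}^mu_j^{m-k}\,t^{k-1}.
\]
With $a_k=\sum_ju_j^{m-k}$ and $b_k=\sum_j\beta_ju_j^{m-k}$, all the equations hold in this ring. Since $u_1^{m^m-1}\ne0$ there, $u_1^{m^m-1}\notin[\bff]$.
\end{proof}

Here $d=2$ and $N=10m$. So for no constant $c$ is the exponent always bounded by $d^{cN}$, or by $c^Nd^N$. For explicit systems the upper and lower bounds meet.

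\begin{corollary}
For $d\ge2$, let $M(n,d)$ be the least $M$ such that $f^M\in[\bff]$ for every system \eqref{eq:explicit} and every $f\in\sqrt{[\bff]}$ of order at most $1$. Then $M(n,d)=(nd)^{\Theta(n)}$.
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{thm:explicit}. The system with $\xi=0$ and constraints $x_{i+1}-x_i^d$ and $x_n^d$ gives $M(n,d)\ge d^n$. For $n\ge10$, Theorem \ref{thm:super} gives $M(n,d)\ge m^m$ with $m=\lfloor n/5\rfloor$. Take the geometric mean of the two lower bounds.
\end{proof}

\begin{remark}
For general first order systems and large $N$, the least constant $C(N)$ in a bound $M\le C(N)d^N$ lies between $N^{cN}$, for some $c>0$, and $(2N)^{2N^2}$. We have not closed this gap. It comes entirely from Proposition \ref{prop:uniform}. If that proposition held with $\delta=N^{O(1)}d$, the proof of Theorem \ref{thm:hom} would give $C(N)=N^{O(N)}$.
\end{remark}

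\end{document}
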